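\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dv}{div}
\newcommand{\nor}{\mathrm{norm}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dn}{\mathrm{d}_\nabla}
\newcommand{\En}{\mathcal E}

\title{Long-time existence and a curvature bound for the Yang-Mills heat equation on four-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}


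\begin{document}

\maketitle

\begin{abstract}
We prove that solutions of the Yang-Mills heat equation over a compact
Riemannian four-manifold with boundary exist for all time. The
boundary condition may be of Neumann type, or of Dirichlet type with
arbitrary boundary values. There is no restriction on the initial
energy, on the compact structure group, or on the shape of the
boundary. The proof is quantitative. It bounds the curvature by an
iterated exponential function of time, with the number of iterations
controlled by the initial energy alone. This bound also holds on
closed manifolds.
\end{abstract}

\section{Introduction}

This paper shows that the Yang-Mills heat equation develops no
finite-time singularities on four-manifolds with boundary, and it
estimates how fast the curvature of a solution can grow.

Let $E$ be a vector bundle with compact structure group over a compact
Riemannian manifold $M$. A time-dependent connection $\nabla(t)$ in
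$E$, with curvature $F=F(t)$, solves the Yang-Mills heat equation if
\begin{equation}\label{YM}
\frac{\partial}{\partial t}\nabla=-\dn^*F.
\end{equation}
This is the gradient flow of one half of the energy
$\YM=\int_M|F|^2$. On closed manifolds, the existence question is
settled. Solutions are global in dimensions~2 and~3 by the work of
R{\aa}de~\cite{Ra92}, and they may blow up in dimensions~5 and
higher~\cite{Na94}. In the critical dimension~4, Struwe~\cite{St94}
showed that a singularity can only arise from concentration of energy.
Schlatter, Struwe, and Tahvildar-Zadeh~\cite{SST98} excluded
finite-time concentration for equivariant solutions on the ball and
conjectured that it never occurs. Waldron~\cite{Wa19} proved the
conjecture on manifolds without boundary.

When $\partial M$ is nonempty, there are two natural boundary
conditions. The Neumann condition requires the normal component of $F$
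to vanish. The Dirichlet condition fixes the connection induced on
$\partial M$. Marini~\cite{Ma92} studied the corresponding elliptic
problems. For the heat equation, Charalambous and Gross~\cite{CG13}
proved long-time existence in dimension~3, and Donaldson~\cite{Do92}
treated a Dirichlet problem for Hermitian metrics on holomorphic
bundles. Pulemotov~\cite{Pu08} obtained curvature bounds under the
Neumann condition and under the Dirichlet condition with flat boundary
values. In dimension~4, his theorem assumes that $\partial M$ is
convex and that the initial energy is small. Waldron's theorem is
local and rules out singularities in the interior of $M$ for any
energy, but it does not apply at the points of~$\partial M$.

Our main result, Theorem~\ref{thm bound}, needs neither convexity nor
small energy, and it allows arbitrary Dirichlet data. It states that,
if $\dim M=4$, every smooth solution of~\eqref{YM} subject to either
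boundary condition satisfies
\begin{equation}\label{intro bound}
\sup_M|F(t)|\le\underbrace{\exp\circ\cdots\circ\exp}_{N}\,(C_0+t),
\qquad N\le c_0\,(1+\YM(0)).
\end{equation}
Here, $c_0$ is an absolute constant, and $C_0$ depends on $M$ and
$\nabla(0)$. Theorem~\ref{thm exist} deduces long-time existence. We
are not aware of an earlier explicit bound on $\sup_M|F(t)|$ for
general initial data even when $M$ is closed. No bound independent of
$t$ is possible, since equivariant solutions on the ball can
concentrate as $t\to\infty$; see~\cite{SST98}
and~\cite[Chapter~4]{Wa14}.

We do not use the theorem of~\cite{Wa19}, but our strategy comes from
that paper. Suppose energy is concentrated in a ball of radius
$\lambda$, surrounded by a long annulus of small energy, called a
neck. Waldron follows the second moment $\int r^2|F|^2$, which has
size $\lambda^2$, by means of the stress-energy tensor. With the
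optimal decay rates of $F$ and $\dn^*F$ in the neck, he shows that
quickly shrinking $\lambda$ by a fixed factor dissipates energy of
order at least $1/|\log\lambda|$. The divergence of the harmonic
series then prevents $\lambda$ from reaching~0.

This argument has almost no room for errors, which is the source of
the difficulty at $\partial M$. In coordinates that flatten the
boundary, the second fundamental form contributes a term of size
$\lambda$ to the derivative of a quantity of size $\lambda^2$. For the
same reason, doubling $M$ does not reduce the problem to the closed
case: the doubled metric is in general only Lipschitz. We measure the
second moment from a point displaced slightly into $M$ in the Neumann
case and slightly out of $M$ in the Dirichlet case. As in the
Pohozaev identity on a star-shaped domain, the dangerous term then
becomes a boundary integral with a favorable sign.

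The decay estimates must also be proved up to the boundary. We derive
them from two gauge-invariant Hardy inequalities. The one for 2-forms
is an integrated version of the refined Kato inequality, which was
used for stationary Yang-Mills fields in~\cite{Ra93,GP97}. The one for
1-forms is related to the Hardy-Leray inequalities for divergence-free
vector fields of~\cite{CM08,Ha23}. We prove it by completing a square
with the conformal Killing operator. Both proofs use only integration
by parts, so they tolerate a curved boundary and a nonflat connection.
Finally, an induction on the amount of concentrated energy takes us
from one neck to the bound~\eqref{intro bound}.

Section~\ref{sec YM} states the results and collects the basic
identities. Section~\ref{sec Hardy} proves the Hardy inequalities, and
Section~\ref{sec neck} applies them in a neck.
Section~\ref{sec time} estimates the time that energy needs to
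concentrate. Section~\ref{sec proofs} completes the proofs.

\section{The Yang-Mills heat equation}\label{sec YM}

From now on, $M$ is a smooth compact Riemannian manifold of
dimension~4 with metric $g$ and smooth, possibly empty, boundary. We
write $D$ for the Levi-Civita connection, $\Rm$ for its curvature,
$\nu$ for the outward unit normal, and
$\II(Y,Z)=\langle D_Y\nu,Z\rangle$ for the second fundamental form.
Integrals are taken with respect to the Riemannian measures, and over
$M$ if no domain is shown. The symbol $\|\cdot\|_p$ denotes the norm
of $L^p(M)$, and $\|\cdot\|=\|\cdot\|_2$.

Let $E$ be a vector bundle over $M$ with compact structure group
$G\subset\mathrm O(d)$. Connections are compatible with $G$, and forms
take values in $\Ad E$. We use the fiber metric
$\langle a,b\rangle=-\trace ab$, for which $|[a,b]|\le2|a||b|$. The
norms of forms are such that the interior product $\iota_Y$ is adjoint
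to exterior multiplication by $Y$. Green's formula reads
\begin{equation}\label{Green}
\int\bigl(\langle\dn\phi,\psi\rangle-\langle\phi,\dn^*\psi\rangle\bigr)
=\int_{\partial M}\langle\phi,\iota_\nu\psi\rangle.
\end{equation}
The letters $C$ and $c$ denote positive absolute constants, which may
change from line to line. The constants in $O(\cdot)$ are absolute as
well.

Put $J=\dn^*F$. By a \emph{solution} on an interval $I$ we mean a
connection $\nabla(t)$ that is smooth on $I\times M$, obeys~\eqref{YM},
and satisfies one of the conditions
\begin{align}
F_{\nor}&=0\quad\text{on }I\times\partial M,\tag{N}\label{N}\\
J_{\tan}&=0\quad\text{on }I\times\partial M.\tag{D}\label{D}
\end{align}
Condition~\eqref{D} says that the connection $\nabla^\partial$ induced
on $\partial M$ does not depend on $t$. Its curvature
$F^\partial=F_{\tan}$ is arbitrary. The absolute boundary condition
of~\cite{Pu08} is~\eqref{N}, and the relative one is~\eqref{D} with
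$F^\partial=0$. (The equation in~\cite{Pu08} differs from~\eqref{YM}
by a factor of~2 in the time variable.)

Set $\YM(t)=\|F(t)\|^2$, and let $\exp_N$ be the $N$-fold iterate of
the exponential function. Here are the main results.

\begin{theorem}\label{thm bound}
There is an absolute constant $c_0$ with the following property. If
$\nabla(t)$ is a solution on $[0,T)$, where $0<T\le\infty$, then
\[
\sup_M|F(t)|\le\exp_N(C_0+t),\qquad t\in[0,T).
\]
The integer $N$ depends only on $\YM(0)$ and does not exceed
$c_0(1+\YM(0))$. The constant $C_0$ depends only on $M$ and
$\nabla(0)$.
\end{theorem}

A gauge transformation $U$ acts on connections by
$U^*\nabla=U^{-1}\circ\nabla\circ U$.

\begin{theorem}\label{thm exist}
Fix one of the conditions~\eqref{N} and~\eqref{D}.
\begin{enumerate}
\item Every solution on $[0,T)$ extends uniquely to a solution on
$[0,\infty)$.
\item For every smooth connection $\nabla_0$ in $E$, there are a
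solution $\nabla(t)$ on $(0,\infty)$ and smooth gauge transformations
$U(t)$ such that $U(t)^*\nabla(t)\to\nabla_0$ in $L^8$ as $t\to0$. In
case~\eqref{D}, $U(t)$ is the identity over $\partial M$, and
$\nabla(t)$ induces the same connection on $\partial M$ as $\nabla_0$.
\end{enumerate}
\end{theorem}

The second statement assumes no compatibility between $\nabla_0$ and
the boundary condition. The proofs are completed in
Section~\ref{sec proofs}.

We will use the following standard consequences of~\eqref{YM}, the
Bianchi identity, and the Bochner-Weitzenb\"ock formula:
\begin{align}
\partial_tF&=-\dn J,\qquad \dn^*J=0,\label{evol F}\\
\nabla^*\nabla F&=\dn J+O\bigl((|F|+|{\Rm}|)|F|\bigr),\label{Weitz}\\
\partial_tJ&=-\nabla^*\nabla J+O\bigl((|F|+|{\Rm}|)|J|\bigr).\label{evol J}
\end{align}
A 1-form $\omega$ satisfies the \emph{absolute} boundary condition if
$\iota_\nu\omega$ and $\iota_\nu\dn\omega$ vanish on $\partial M$. It
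satisfies the \emph{relative} one if $\omega_{\tan}$ and $\dn^*\omega$
vanish there. Differentiating along $\partial M$, we find in these two
cases, respectively,
\begin{align}
(\nabla_\nu\omega)(Y)&=(\nabla_Y\omega)(\nu)=-\omega(D_Y\nu),
\qquad Y\in T\partial M,\label{abs}\\
(\nabla_\nu\omega)(\nu)&=-(\trace\II)\,\omega(\nu).\nonumber
\end{align}
Therefore, in either case,
\begin{equation}\label{bdry 1form}
|\langle\nabla_\nu\omega,\omega\rangle|
+|\langle(\nabla_i\omega)(\nu),\omega_i\rangle|\le C|{\II}||\omega|^2
\quad\text{on }\partial M.
\end{equation}
Here and in similar formulas, indices refer to an orthonormal frame
and repeated indices are summed.

Define a function $\Theta$ on $\partial M$ by $\Theta=0$ in
case~\eqref{N} and by
$\Theta=|F^\partial|+|\dd_{\nabla^\partial}^*F^\partial|$ in
case~\eqref{D}. It does not depend on time.

\begin{lemma}\label{lem bdry}
The form $J$ satisfies the absolute boundary condition in
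case~\eqref{N} and the relative one in case~\eqref{D}. In both cases,
$\langle J,\iota_\nu F\rangle=0$ on $\partial M$, and every smooth
function $w\ge0$ on $\partial M$ satisfies
\begin{equation}\label{bdry F}
\int_{\partial M}w\langle\nabla_\nu F,F\rangle\le
C\int_{\partial M}\Bigl(w|{\II}||F|^2+(w+|\dd w|)\,\Theta|F|\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Regard $\psi=\iota_\nu F$ as a 1-form on $\partial M$. The symmetry of
$\II$ gives $J(\nu)=-\dd^*_{\nabla^\partial}\psi$,
while~\eqref{evol F} gives $\iota_\nu\dn J=-\partial_t\psi$ and
$\dn^*J=0$. The assertions about $J$ follow. Next, the definition of
$J$ expresses the normal component of $\nabla_\nu F$ through
tangential derivatives, and the Bianchi identity does the same for the
tangential component. The result is
\[
\langle\nabla_\nu F,F\rangle=
\langle\dd^*_{\nabla^\partial}F^\partial-J_{\tan},\psi\rangle
+\langle\dd_{\nabla^\partial}\psi,F^\partial\rangle+O(|{\II}||F|^2).
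\]
In case~\eqref{N}, we have $\psi=0$. In case~\eqref{D}, we use
$J_{\tan}=0$, multiply by $w$, and integrate the second term by parts
on the closed manifold $\partial M$.
\end{proof}

The stress-energy tensor is
\[
S(Y,Z)=\langle\iota_YF,\iota_ZF\rangle-\tfrac12|F|^2\langle Y,Z\rangle.
\]
It is trace-free because $\dim M=4$. The next lemma is the weighted
energy identity of~\cite[Section~2]{Wa19} with its boundary term.

\begin{lemma}\label{lem energy}
For every smooth function $\chi$ on $M$,
\begin{align}
\frac12\frac{\dd}{\dd t}\int\chi|F|^2+\int\chi|J|^2
&=\int\langle J,\iota_{\grad\chi}F\rangle\label{energy1}\\
&=\int\langle S,D^2\chi\rangle-\int_{\partial M}S(\nu,\grad\chi).
\label{energy2}
\end{align}
Moreover, every vector $Z$ at a point of $\partial M$ satisfies
\begin{equation}\label{sign}
-S(\nu,Z)\ge\pm\tfrac12|F|^2\langle\nu,Z\rangle-C\Theta|F||Z|,
\end{equation}
with the upper sign in case~\eqref{N} and the lower sign in
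case~\eqref{D}.
\end{lemma}

\begin{proof}
Formula~\eqref{energy1} follows from~\eqref{evol F}, \eqref{Green},
and $\langle J,\iota_\nu F\rangle=0$. The Bianchi identity implies
$\langle F_{ik},\nabla_iF_{jk}\rangle=\frac12\nabla_j|F|^2$. Hence
$(\dv S)(Z)=-\langle J,\iota_ZF\rangle$, and the divergence theorem
yields~\eqref{energy2}. In case~\eqref{N}, we have
$S(\nu,Z)=-\frac12|F|^2\langle\nu,Z\rangle$. In case~\eqref{D},
inequality~\eqref{sign} follows from
\[
S(\nu,Z)=\bigl(\tfrac12|F|^2-|F^\partial|^2\bigr)\langle\nu,Z\rangle
+\langle\iota_\nu F,\iota_{Z_{\tan}}F^\partial\rangle.\qedhere
\]
\end{proof}

Let $\En$ be an upper bound for $\YM(0)$. Taking $\chi=1$, we see that
\begin{equation}\label{global}
\YM(t)+2\int_0^t\|J\|^2\,\dd s\le\En.
\end{equation}
We write $C_\En$ for positive constants depending only on $\En$.

\section{Two Hardy inequalities}\label{sec Hardy}

Throughout the paper, $\epsilon\in(0,1)$ is a small absolute constant.
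It is subject to finitely many conditions of the form $C\epsilon\le1$,
where $C$ does not depend on $\epsilon$.

Consider coordinates that identify an open subset of $M$ with the ball
$\{|x|<4\}$ or the half-ball $\{|x|<4,\ x^4\ge0\}$. Let $\gamma$ be
the supremum of $\Theta$ over the boundary points in this set, with
$\gamma=0$ for the ball. We call the coordinates a \emph{standard
chart} if
\[
g_{ij}(0)=\delta_{ij},\qquad\|g_{ij}-\delta_{ij}\|_{C^2}\le\epsilon,
\qquad\gamma\le\epsilon,
\]
and if, for the half-ball, $g_{i4}=\delta_{i4}$. \emph{Rescaling by
$L$} means replacing $x$, $g$, $t$ by $x/L$, $g/L^2$, $t/L^2$. It
preserves the equation, the boundary conditions, the energy of every
set, and $\int\|J\|^2\dd t$. If $L\le1$, it turns a standard chart,
restricted to $|x|<4L$, into a standard chart in which $\gamma$ is
replaced by at most $L^2\gamma$.

Fix a standard chart. Put $r=|x|$ and $X=x^i\partial_i$. Then
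\begin{equation}\label{X}
Xr=r,\quad r\grad r=X+O(\epsilon r^2),\quad
DX=\mathrm{Id}+O(\epsilon r),\quad D^2X=O(\epsilon).
\end{equation}
Also, $|{\Rm}|+|{\II}|\le C\epsilon$. Both $X$ and $\grad r$ are
tangent to $\partial M$.

In Sections~\ref{sec Hardy}--\ref{sec time}, the letters $\rho$ and
$\sigma$ denote dyadic numbers, that is, integer powers of~2, not
exceeding~1. Set
\begin{gather*}
A_\sigma=\{\sigma\le r\le2\sigma\},\qquad
[\omega]_\sigma^2=\int_{A_\sigma}\bigl(|\omega|^2+r^2|\nabla\omega|^2\bigr),\\
e_\sigma=\|F\|_{L^2(A_\sigma)},\qquad
\epsilon_\sigma=e_\sigma+\epsilon\sigma,\\
k_{\rho\sigma}=\min\{\rho/\sigma,\sigma/\rho\},\qquad
u_{\rho\sigma}=\min\{1,\rho/\sigma\}.
\end{gather*}
The Sobolev and trace inequalities on $A_\sigma$, applied to
$|\omega|$, give
\begin{align}
\sigma^2\int_{A_\sigma}(|F|+\epsilon)|\omega|^2
+\sigma^2\int_{A_\sigma\cap\partial M}\epsilon|\omega|^2
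&\le C\epsilon_\sigma[\omega]_\sigma^2,\label{Sob}\\
\int_{A_\sigma\cap\partial M}|\omega|&\le C\sigma[\omega]_\sigma.
\label{trace}
\end{align}

Given $\rho$, introduce the radial functions
\[
u=\frac{\rho}{r+\rho},\quad v=u(1-u),\quad W_1=r^4u^4,\quad
W_2=\frac{r^6u^8}{\rho^4},\quad\widehat W=\Bigl(1+\frac v8\Bigr)W_2.
\]
On $A_\sigma$, the functions $u$, $W_1$, and $W_2$ are comparable to
$u_{\rho\sigma}$, $\sigma^4u_{\rho\sigma}^4$, and
$\sigma^2k_{\rho\sigma}^4$. For 1-forms $\omega$ and $\omega'$, define
\[
Q_\rho(\omega,\omega')=\int W_1\Bigl(\Bigl(1+\frac v8\Bigr)
\langle\omega,\omega'\rangle+\frac3{r^2}\langle\omega(X),\omega'(X)\rangle\Bigr).
\]
In the next two lemmas, $\nabla$ is any connection, and $\omega$ is
smooth with compact support in $\{0<r\le2\}$. The support may meet
$\partial M$.

\begin{lemma}\label{lem H1}
If the 1-form $\omega$ satisfies the absolute or the relative boundary
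condition, then
\begin{align*}
c\rho^2[\omega]_\rho^2\le Q_\rho(\omega,\nabla^*\nabla\omega)
&+C\sum_\sigma u_{\rho\sigma}^4\epsilon_\sigma\sigma^2[\omega]_\sigma^2\\
&+C\int W_1|\dn^*\omega|\bigl(|\dn^*\omega|+r^{-1}|\omega|\bigr).
\end{align*}
\end{lemma}

\begin{lemma}\label{lem H2}
Every 2-form $\omega$ satisfies
\begin{align*}
c[\omega]_\rho^2\le\int\langle\nabla\omega,\nabla(\widehat W\omega)\rangle
&+C\sum_\sigma k_{\rho\sigma}^4\epsilon_\sigma[\omega]_\sigma^2\\
&+C\int\frac{uW_2}r|\omega|\bigl(|\dn\omega|+|\dn^*\omega|\bigr).
\end{align*}
\end{lemma}

The proofs begin in the same way. Let $W$ be $W_1$ or $W_2$. A dot
denotes $r\,\dd/\dd r$, so $\dot u=-v$ and $\dot v=(2u-1)v$. The
function $a=\dot W/W$ equals $4u$ or $8u-2$, respectively. Let $\mu$
be the measure with density $Wr^{-2}$. We write $\simeq$ and $\succeq$
for equality and inequality up to the last two terms in the lemma
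being proved. By~\eqref{Sob}, these terms absorb $\int W|F||\omega|^2$
and $\epsilon\int_{\partial M}W|\omega|^2$. They also absorb the
errors caused by $\Rm$ and by the remainders in~\eqref{X}.

Let $h$ be a fixed polynomial in $u$. Since $X$ is tangent to
$\partial M$, we have
\begin{align}
\int h\,X(|\omega|^2)\,\dd\mu&\simeq-\int\bigl(\dot h+(a+2)h\bigr)|\omega|^2\,\dd\mu,
\label{ibp1}\\
\int\langle\nabla\omega,\nabla(hW\omega)\rangle&\simeq
\int hW|\nabla\omega|^2+\frac12\int(\dot h+ah)X(|\omega|^2)\,\dd\mu.
\label{ibp2}
\end{align}
Take $h=v$ in~\eqref{ibp2} and put $\tilde a=a+2u-1$.
By~\eqref{ibp1}, the last term becomes
$-\frac12\int v(\dot{\tilde a}+\tilde a^2+2\tilde a)|\omega|^2\dd\mu$.
For both weights, $\dot{\tilde a}\le0$ and $|\tilde a+1|\le8$.
Consequently,
\begin{equation}\label{grad}
\begin{split}
6\int v|\omega|^2\,\dd\mu&+\frac18\int\langle\nabla\omega,\nabla(vW\omega)\rangle\\
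&\succeq\int v\Bigl(2|\omega|^2+\frac{r^2}8|\nabla\omega|^2\Bigr)\dd\mu
\ge c\,\frac{W(\rho)}{\rho^2}[\omega]_\rho^2.
\end{split}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem H1}]
Put $\phi=\omega(X)$ and
\[
I_1=\int W\langle\nabla^*\nabla\omega,\omega\rangle,\qquad
I_2=\int\langle(\nabla^*\nabla\omega)(X),\phi\rangle\,\dd\mu.
\]
By~\eqref{bdry 1form}, the left-hand side of~\eqref{ibp2} may be
replaced by $\int hW\langle\nabla^*\nabla\omega,\omega\rangle$. In
view of~\eqref{grad}, it is enough to show that
\begin{equation}\label{H1 goal}
I_1+3I_2\succeq6\int v|\omega|^2\,\dd\mu.
\end{equation}

Consider the tensor $P_{ij}=\nabla_i\omega_j+ar^{-2}X_i\omega_j$.
Twice the squared norm of its trace-free symmetric part equals
\begin{equation}\label{square}
|P|^2+\langle P_{ij},P_{ji}\rangle-\tfrac12|P_{ii}|^2\ge0.
\end{equation}
We integrate each term against $W$. Formulas~\eqref{ibp1}
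and~\eqref{ibp2} give
\begin{align*}
\int W|P|^2&\simeq I_1+\int\Bigl(\frac a2X(|\omega|^2)+a^2|\omega|^2\Bigr)\dd\mu\\
&\simeq I_1+\int\Bigl(\frac{a^2}2-a-\frac{\dot a}2\Bigr)|\omega|^2\,\dd\mu.
\end{align*}
For the second term, set
$I_3=\int aX_j\langle\omega_i,\nabla_i\omega_j\rangle\,\dd\mu$. We
have $X_j\nabla_i\omega_j=\nabla_i\phi-\omega_i+O(\epsilon r|\omega|)$.
Also, $\langle\omega(\nu),\phi\rangle=0$ on $\partial M$ under either
boundary condition. Integration by parts yields
\[
I_3\simeq-\int\Bigl(a|\omega|^2+(\dot a+a^2-2a)\frac{|\phi|^2}{r^2}\Bigr)\dd\mu.
\]
Next, $\nabla_j\nabla_i\omega_j=-\nabla_i\dn^*\omega+O((|F|+\epsilon)|\omega|)$.
Two integrations by parts therefore give
$\int W\langle\nabla_i\omega_j,\nabla_j\omega_i\rangle\simeq-I_3$. The
first boundary term is controlled by~\eqref{bdry 1form}, and the
second vanishes because $\langle\dn^*\omega,\omega(\nu)\rangle=0$.
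Thus,
\begin{align*}
\int W\langle P_{ij},P_{ji}\rangle
&\simeq-I_3+2I_3+\int a^2\frac{|\phi|^2}{r^2}\,\dd\mu\\
&\simeq\int\Bigl(-a|\omega|^2+(2a-\dot a)\frac{|\phi|^2}{r^2}\Bigr)\dd\mu.
\end{align*}
Finally, $\int W|P_{ii}|^2\simeq\int a^2r^{-2}|\phi|^2\dd\mu$. Since
$a(4-a)=16v$ and $\dot a=-4v$, inequality~\eqref{square} implies
\begin{equation}\label{I1}
I_1\succeq\int v\Bigl(6|\omega|^2-12\frac{|\phi|^2}{r^2}\Bigr)\dd\mu.
\end{equation}

It remains to estimate $I_2$. By~\eqref{X},
\[
\nabla^*\nabla\phi=(\nabla^*\nabla\omega)(X)+2\dn^*\omega
+O(\epsilon r|\nabla\omega|+\epsilon|\omega|).
\]
On $\partial M$, we have $\phi=0$ in the relative case. In the
absolute case, \eqref{abs} and~\eqref{X} give
$|\nabla_\nu\phi|\le C\epsilon r|\omega|$. With $w=\sqrt W/r$, it
follows that
\[
I_2\simeq\int\langle\nabla\phi,\nabla(w^2\phi)\rangle
=\int\bigl(|\nabla(w\phi)|^2-|\dd w|^2|\phi|^2\bigr).
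\]
Expanding $\int|\nabla(w\phi)+r^{-2}X\otimes w\phi|^2\ge0$ and
integrating the cross term by parts, we obtain the classical
inequality $\int|\nabla(w\phi)|^2\succeq\int r^{-2}|w\phi|^2$. As
$\dot w=(2u-1)w$ and $1-(2u-1)^2=4v$, we conclude that
$I_2\succeq4\int vr^{-2}|\phi|^2\dd\mu$. Together with~\eqref{I1},
this proves~\eqref{H1 goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem H2}]
Given a vector $V$ and an orthonormal frame $Y_1,\dots,Y_4$, put
\[
P_i=V_i\,\omega-\tfrac13\iota_{Y_i}(V\wedge\omega)-\tfrac13Y_i\wedge\iota_V\omega.
\]
Then
\[
\sum_i|P_i|^2=|V|^2|\omega|^2-\tfrac13|V\wedge\omega|^2-\tfrac13|\iota_V\omega|^2
=\tfrac23|V|^2|\omega|^2.
\]
Expanding $\sum_i|\nabla_i\omega-P_i|^2\ge0$ gives the refined Kato
inequality in the form
\[
|\nabla\omega|^2\ge V(|\omega|^2)-\tfrac23|V|^2|\omega|^2
-\tfrac23|V||\omega|\bigl(|\dn\omega|+|\dn^*\omega|\bigr).
\]
Choose $V=-6ur^{-2}X$. Since $a=8u-2$, formulas~\eqref{ibp2}
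and~\eqref{ibp1} yield
\begin{align*}
\int\langle\nabla\omega,\nabla(W\omega)\rangle
&\succeq-\int\bigl((2u+1)X(|\omega|^2)+24u^2|\omega|^2\bigr)\dd\mu\\
&\simeq\int\bigl(-2v+8u(2u+1)-24u^2\bigr)|\omega|^2\,\dd\mu
=6\int v|\omega|^2\,\dd\mu.
\end{align*}
Now apply~\eqref{grad}.
\end{proof}

\section{Decay estimates in a neck}\label{sec neck}

We return to a solution $\nabla(t)$ and keep working in a standard
chart. Fix a dyadic number $\lambda\le\frac14$. In this section,
$\rho$ and $\sigma$ range over the dyadic numbers in $[\lambda,1]$.
There are
\[
\ell=\log_2(2/\lambda)
\]
of them. The neck assumption is
\begin{equation}\label{neck}
\int_{\lambda\le r\le2}|F|^2\le\epsilon^2.
\end{equation}

Choose a smooth radial function $\zeta$ with values in $[0,1]$,
supported in $\{\lambda\le r\le2\}$ and equal to~1 on
$\{2\lambda\le r\le1\}$, such that $r|\zeta'|+r^2|\zeta''|\le C$. Put
\[
f_\sigma=[\zeta F]_\sigma,\quad
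b_\sigma=\sigma\|\zeta J\|_{L^2(A_\sigma)},\quad
\beta_\sigma=\sigma[\zeta J]_\sigma,\quad
\mathcal Q_\rho=Q_\rho(\zeta J,\zeta J).
\]
Observe that $b_\sigma\le\beta_\sigma$ and
\begin{equation}\label{Q size}
c\sum_\sigma\frac{\min\{\sigma,\rho\}^4}{\sigma^2}\,b_\sigma^2
\le\mathcal Q_\rho\le C\rho^4\|J\|^2.
\end{equation}
Let $\mathbf 1_\sigma$ equal~1 if $\sigma\in\{\lambda,1\}$ and~0
otherwise.

\begin{lemma}\label{lem system}
At every time and for every $\rho$,
\begin{align}
cf_\rho^2&\le\int\widehat W\zeta^2\langle\dn J,F\rangle
+C\sum_\sigma k_{\rho\sigma}^4\,\mathbf 1_\sigma e_\sigma(e_\sigma+f_\sigma)
\nonumber\\
&\quad+C\sum_\sigma k_{\rho\sigma}^4
\bigl(\epsilon_\sigma f_\sigma+u_{\rho\sigma}b_\sigma+\gamma\sigma^2\bigr)f_\sigma,
\label{sys F}\\
\frac{\dd\mathcal Q_\rho}{\dd t}+c\beta_\rho^2&\le
C\sum_\sigma u_{\rho\sigma}^4\Bigl(\epsilon_\sigma\beta_\sigma^2
+\mathbf 1_\sigma\,\sigma\|J\|\bigl(\sigma\|J\|+\beta_\sigma\bigr)\Bigr).
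\label{sys J}
\end{align}
\end{lemma}

\begin{proof}
For any form $\omega$, the identity
$\zeta\nabla\omega=\nabla(\zeta\omega)-\dd\zeta\otimes\omega$ implies
\begin{equation}\label{comm}
|\zeta\omega|\,|\nabla^*\nabla(\zeta\omega)-\zeta\nabla^*\nabla\omega|
\le C\mathbf 1_\sigma\,\frac{|\omega|}{r^2}\bigl(|\omega|+r|\nabla(\zeta\omega)|\bigr)
\quad\text{on }A_\sigma.
\end{equation}
Apply Lemma~\ref{lem H2} to $\zeta F$, noting that
$|\dn(\zeta F)|+|\dn^*(\zeta F)|\le\zeta|J|+C|\dd\zeta||F|$. As
$\partial_\nu\zeta=0$, the main term in that lemma equals
\[
\int\widehat W\langle\nabla^*\nabla(\zeta F),\zeta F\rangle
+\int_{\partial M}\widehat W\zeta^2\langle\nabla_\nu F,F\rangle.
\]
We estimate the first integral by~\eqref{comm}, \eqref{Weitz},
and~\eqref{Sob}. For the second, we use~\eqref{bdry F} with
$w=\widehat W\zeta^2$, for which $w+|\dd w|\le CW_2\zeta/r$, followed
by~\eqref{Sob} and~\eqref{trace}. This proves~\eqref{sys F}.

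Since $\grad\zeta$ is tangent to $\partial M$, the form $\zeta J$
satisfies the same boundary condition as $J$. Also,
$|\dn^*(\zeta J)|\le|\dd\zeta||J|$ by~\eqref{evol F}. Substitute
\eqref{evol J} into
$\dd\mathcal Q_\rho/\dd t=2Q_\rho(\zeta J,\zeta\partial_tJ)$. Then
\eqref{comm}, \eqref{Sob}, and Lemma~\ref{lem H1} give~\eqref{sys J}.
\end{proof}

The first consequence holds at a single time. Its exponents are not
optimal.

\begin{lemma}\label{lem static}
At any time when~\eqref{neck} holds, we have
\begin{align}
e_\rho^2&\le C\sum_\sigma k_{\rho\sigma}^3b_\sigma^2
+Ce_\lambda^2\frac{\lambda^3}{\rho^3}+C\epsilon^2\rho^3,\label{static}\\
\sum_{\rho\le\sigma\le\rho'}\frac{e_\sigma^2}{\sigma^2}
&\le C\Bigl(\|J\|^2+\frac{\lambda^3}{\rho^5}+\rho'\Bigr),
\qquad\rho\le\rho'\le1.\label{static sum}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{Green} and Lemma~\ref{lem bdry}, the integral
in~\eqref{sys F} equals $\int\langle J,\dn^*(\widehat W\zeta^2F)\rangle$.
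It is at most
$C\sum_\sigma k_{\rho\sigma}^4b_\sigma(b_\sigma+f_\sigma+\mathbf 1_\sigma e_\sigma)$.
Since $\epsilon_\sigma\le2\epsilon$, Young's inequality gives
\[
f_\rho^2\le\sum_\sigma k_{\rho\sigma}^4\Bigl(\tfrac16f_\sigma^2
+C\bigl(b_\sigma^2+\epsilon^2\sigma^4+\mathbf 1_\sigma e_\sigma^2\bigr)\Bigr).
\]
Fix a dyadic $\rho_*\in[\lambda,1]$, multiply by $k_{\rho_*\rho}^3$,
and sum over $\rho$. We have
$k_{\rho_*\rho}k_{\rho\sigma}\le k_{\rho_*\sigma}$, and hence
$\sum_\rho k_{\rho_*\rho}^3k_{\rho\sigma}^4\le3k_{\rho_*\sigma}^3$.
The terms with $f_\sigma^2$ can thus be absorbed on the left, and
$f_{\rho_*}^2$ is bounded by the right-hand side of~\eqref{static} at
$\rho_*$. Now $e_{\rho_*}\le f_{\rho_*}$ unless
$\rho_*\in\{\lambda,1\}$, in which case~\eqref{static} is trivial.
Inequality~\eqref{static sum} follows by summation, because
$\sum_\rho\rho^{-2}k_{\rho\sigma}^3\le C\sigma^{-2}$ and
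$\sum_\sigma\sigma^{-2}b_\sigma^2\le\|J\|^2$.
\end{proof}

The next result gives the optimal rates $|J|\sim r^{-3}$ and
$|F|\sim r^{-4}$ in an averaged sense. It plays the role of the decay
theorem in~\cite{Wa19}.

\begin{proposition}\label{prop decay}
Let $\tau\in[1,4]$. Suppose~\eqref{neck} holds for
$t\in[\frac14,\tau]$. Define
\[
\delta^2=\int_{1/4}^\tau\|J\|^2\,\dd t,\qquad
\eta^2=\int_{1/4}^\tau\sum_\sigma\sigma e_\sigma^2\,\dd t,\qquad
H=\delta+\eta+\gamma\ell,
\]
and assume $\delta\le\epsilon$. Then, for $2\lambda\le\rho\le\frac12$,
\begin{align}
\int_1^\tau\!\!\int_{A_\rho}r^2|J|^2\,\dd t&\le C\delta^2(\lambda^2+\rho^4),
\label{decay J}\\
\int_1^\tau[F]_\rho^2\,\dd t&\le C\bigl(\lambda^4\rho^{-4}+H^2\rho^4\bigr),
\label{decay F}\\
\int_{\lambda\le r\le2\rho}r^2|F|^2&\le
C\bigl(\lambda^2e_\lambda^2+\delta^2(\lambda^2+\rho^4)+\rho^5\bigr),
\qquad t\in[1,\tau].\label{decay mom}
\end{align}
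\end{proposition}

\begin{proof}
Let $\psi(t)$ be a smooth function with values in $[0,1]$ such that
$\psi(\frac14)=0$ and $|\psi'|\le C$. Write $\bar\epsilon_\sigma$ for
the maximum of $\epsilon_\sigma$ over the support of $\psi$ in
$[\frac14,\tau]$, and set
\[
Y_\rho=\max_{[1/4,\tau]}\psi\mathcal Q_\rho+\int_{1/4}^\tau\psi\beta_\rho^2\,\dd t.
\]
Multiply~\eqref{sys J} by $\psi$ and integrate. Young's inequality
and~\eqref{Q size} yield
\begin{equation}\label{Y}
Y_\rho\le C\delta^2(\lambda^2+\rho^4)
+\sum_\sigma u_{\rho\sigma}^4a_\sigma Y_\sigma,\qquad
a_\sigma=C\bar\epsilon_\sigma+\tfrac1{20}\mathbf 1_\sigma.
\end{equation}
We use this inequality twice.

First, take $\psi=1$ on $[\frac12,\tau]$. We have $a_\sigma\le\frac16$.
The sequence $p_\rho=\lambda\rho+\rho^3$ satisfies
$p_\rho\ge\lambda^2+\rho^4$ and
$\sum_\sigma u_{\rho\sigma}^4p_\sigma\le3p_\rho$. Considering the
maximum of $Y_\rho/p_\rho$ in~\eqref{Y}, we get
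$Y_\rho\le C\delta^2p_\rho$. By~\eqref{Q size}, it follows that
$b_\rho^2\le C\delta^2(\lambda/\rho+\rho)$ for $t\ge\frac12$.
Then~\eqref{static} gives
$e_\rho^2\le C\epsilon^2(\lambda/\rho+\rho)$ at those times, so
\begin{equation}\label{Dini}
\sum_\sigma\max_{[1/2,\tau]}\epsilon_\sigma\le C\epsilon.
\end{equation}

Second, take $\psi=0$ on $[\frac14,\frac12]$ and $\psi=1$ on
$[\frac34,\tau]$. Now $\sum_\sigma a_\sigma\le\frac12$
by~\eqref{Dini}. Since
$u_{\rho\sigma}^4(\lambda^2+\sigma^4)\le\lambda^2+\rho^4$, the same
reasoning shows that
\begin{equation}\label{Y sharp}
\max_{[3/4,\tau]}\mathcal Q_\rho+\int_{3/4}^\tau\beta_\rho^2\,\dd t
\le C\delta^2(\lambda^2+\rho^4).
\end{equation}
This proves~\eqref{decay J}. Furthermore,
\[
\sum_{\sigma'\le\rho}(\sigma')^2k_{\sigma'\sigma}^3
\le C\sigma^{-2}\min\{\sigma,\rho\}^4.
\]
Hence~\eqref{static} and~\eqref{Q size} bound
$\sum_{\sigma\le\rho}\sigma^2e_\sigma^2$ by
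$C(\mathcal Q_\rho+\lambda^2e_\lambda^2+\rho^5)$, and~\eqref{decay mom}
follows from~\eqref{Y sharp}.

To prove~\eqref{decay F}, take $\psi=\xi^4$, where $\xi$ increases
from~0 at $t=\frac34$ to~1 at $t=1$, with $\xi'\le C$, and is constant
elsewhere. By~\eqref{evol F}, the integral in~\eqref{sys F} equals
$-\frac12\frac{\dd}{\dd t}\int\widehat W|\zeta F|^2$. After we
multiply by $\psi$ and integrate in time, it contributes at most
\[
C\sum_\sigma k_{\rho\sigma}^4\sigma^2
\int_{3/4}^\tau\psi'\|\zeta F\|_{L^2(A_\sigma)}^2\,\dd t.
\]
For any $\kappa>0$, Young's inequality gives
$\psi'\le\kappa\sigma^{-1}\psi+C\kappa^{-3}\sigma^3$. Set
$Z_\sigma^2=\int_{3/4}^\tau\psi f_\sigma^2\,\dd t$. Since
$k_{\rho\sigma}^4\sigma^4\le\rho^4$, the contribution is bounded by
$C\kappa\sum_\sigma k_{\rho\sigma}^4\sigma Z_\sigma^2+C\kappa^{-3}\rho^4\eta^2$.
We fix a small absolute $\kappa$ and now put
$p_\rho=\lambda^2\rho^{-2}+H\rho^2$. Inequalities~\eqref{sys F}
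and~\eqref{Y sharp} imply
\begin{equation}\label{Z}
Z_\rho^2\le\sum_\sigma k_{\rho\sigma}^4
\Bigl(C\bar\epsilon_\sigma+\frac\sigma8\Bigr)Z_\sigma^2
+C\sum_\sigma k_{\rho\sigma}^4z_{\rho\sigma}Z_\sigma+Cp_\rho^2,
\end{equation}
where
\[
z_{\rho\sigma}=u_{\rho\sigma}\delta(\lambda+\sigma^2)+\gamma\sigma^2
+\mathbf 1_\sigma p_\sigma.
\]
Here we used that the $L^2$ norms in time of $e_\lambda$ and $e_1$ are
at most $2p_\lambda$ and $p_1$.

We have $k_{\rho\sigma}^2p_\sigma\le p_\rho$ and
$\delta\lambda\le\lambda^2\rho^{-2}+\delta^2\rho^2\le p_\rho$.
Therefore,
\[
\sum_\sigma k_{\rho\sigma}^2z_{\rho\sigma}
\le C\delta(\lambda+\rho^2)+\gamma\ell\rho^2+2p_\rho\le Cp_\rho.
\]
By~\eqref{Dini} and~\eqref{Z}, the number $Z=\max_\rho Z_\rho/p_\rho$
satisfies $Z^2\le\frac12Z^2+CZ+C$. Thus $Z\le C$, which
gives~\eqref{decay F}.
\end{proof}

\section{A concentration time estimate}\label{sec time}

The goal of this section is the following local result. It says that
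gathering almost all the available energy into a very small ball takes
a long time.

\begin{theorem}\label{thm time}
There is an absolute constant $\epsilon_1>0$ with the following
property. Consider a solution on $[0,\tau]$ and a standard chart.
Suppose the numbers $m$ and $\mu\in(0,1)$ satisfy
\begin{gather*}
\int_{r\le2}|F(t)|^2\le m+\epsilon_1,\qquad t\in[0,\tau],\\
\int_{r\le2}|F(0)|^2\le m-\frac{\epsilon^2}2,\qquad
\int_{r\le\mu}|F(\tau)|^2\ge m.
\end{gather*}
Then
\[
\log(1/\mu)\le C_\En(1+\tau)\,\e^{C_\En\gamma\tau}.
\]
\end{theorem}

The main step is to find the cost of reducing the scale by a fixed
factor. As before, $\lambda$ is dyadic and $\ell=\log_2(2/\lambda)$.

\begin{proposition}\label{prop cost}
There is an absolute constant $\epsilon_1\in(0,\epsilon^2/16)$ with
the following property. For every $K\ge2$, one can find a dyadic
$\theta=\theta(\En,K)\in(0,1)$ such that, if $\ell\ge\theta^{-10}$,
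if~\eqref{neck} holds on $[0,\tau]$, and if
\begin{equation}\label{start end}
\int_{\lambda\le r\le K\lambda}|F(0)|^2\ge\frac{\epsilon^2}4,\qquad
\int_{\theta\lambda\le r\le2}|F(\tau)|^2\le2\epsilon_1,
\end{equation}
then
\begin{equation}\label{cost}
(1+\gamma\ell)\,\tau+\ell\int_0^\tau\|J\|^2\,\dd t\ge\theta^2.
\end{equation}
\end{proposition}

\begin{proof}
Assume~\eqref{cost} fails. We will reach a contradiction when $\theta$
is small. No constant below depends on $\theta$. Note that
$\lambda\le\theta$, $\tau\le\theta^2$, and
$\int_0^\tau\|J\|^2\dd t\le\theta^{12}$.

\emph{Step 1. The initial time interval.} Put $L_0=\theta^{-5}\lambda$.
Apply~\eqref{energy1} with a cutoff that equals~1 on
$\{\lambda\le r\le K\lambda\}$, is supported in
$\{\lambda/2\le r\le2K\lambda\}$, and has gradient at most $C/\lambda$.
Up to time $\min\{\tau,L_0^2\}$, the localized energy changes by at
most $2\theta^{12}+C\sqrt{\En}\,\theta^6L_0/\lambda\le C_\En\theta$.
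Thus,
\begin{equation}\label{initial}
\int_{\lambda/2\le r\le2K\lambda}|F(t)|^2\ge\frac{\epsilon^2}8,
\qquad t\le\min\{\tau,L_0^2\}.
\end{equation}
By~\eqref{start end}, this forces $\tau>L_0^2$.

\emph{Step 2. The cutoff radii.} Let $L$ run through the dyadic
numbers in $[L_0,\sqrt\tau]$. There are at most $\ell$ of them. The
intervals $I_L=[L^2,\min\{4L^2,\tau\}]$ cover $[L_0^2,\tau]$. Define
\[
\delta_L^2=\int_{L^2/4}^{\min\{4L^2,\tau\}}\|J\|^2\,\dd t,\qquad
s_L=\frac\theta\ell+\Bigl(\frac\lambda L\Bigr)^{1/5}+L\sqrt{1+\gamma\ell}.
\]
The failure of~\eqref{cost} implies $s_L\le3\theta$ and
\begin{equation}\label{summable}
\sum_L\Bigl(s_L+\frac\ell\theta\,\delta_L^2\Bigr)\le C\theta.
\end{equation}
Let $R=R_L$ be the largest dyadic number with
$R^4\le\lambda^2L^2/s_L$. It is non-decreasing in $L$. Put
$h=\sqrt\theta\,\lambda$. The bounds
$\max\{L,(\lambda/L)^{1/5}\}\le s_L\le1$ show that, for small $\theta$,
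\begin{equation}\label{R}
2K\lambda\le R\le L/2,\qquad R^4\le\lambda^2L\le h^2,\qquad
R^5/L^3\le\theta\lambda^2.
\end{equation}

Rescale by $L$ and apply Proposition~\ref{prop decay}. In the original
chart, \eqref{static sum} gives
$e_\sigma^2\le C(\sigma^2\|J\|^2+\lambda^3\sigma^{-3}+\sigma^3)$. The
quantity $\eta^2$ of the rescaled solution is therefore at most
$C(\delta_L^2+\lambda/L+L^3)$. The rescaled $\gamma\ell$ is at most
$\gamma\ell L^2\le s_L$. Hence $H\le C(\delta_L+s_L)$. In the original
variables, we obtain, for $2\lambda\le\rho\le R$ and $t\in I_L$,
\begin{align}
\int_{I_L}\int_{A_\rho}r^2|J|^2\,\dd t
&\le C\delta_L^2\bigl(\lambda^2+\rho^4L^{-2}\bigr),\label{L J}\\
\int_{I_L}[F]_\rho^2\,\dd t
&\le C\bigl(L^2\lambda^4\rho^{-4}+(\delta_L+s_L)^2\rho^4L^{-2}\bigr),\label{L F}\\
\int_{\lambda\le r\le2R}r^2|F|^2&\le C\lambda^2(e_\lambda^2+\theta).
\label{L mom}
\end{align}
For the last line we used~\eqref{R} and
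$\delta_L^2/s_L\le\ell\delta_L^2/\theta\le\theta$.

\emph{Step 3. The displaced second moment.} Let $\Gamma_{ij}^k$ be the
Christoffel symbols of the chart, and put
$y^k=x^k+\frac12\Gamma_{ij}^k(0)x^ix^j$. Then $D^2y^k=O(\epsilon r)$.
The tensor $\sum_k\dd y^k\otimes\dd y^k-g$ vanishes at the origin and
has covariant derivative $O(\epsilon r)$, so it is $O(\epsilon r^2)$.
Define
\[
q=(y^1)^2+(y^2)^2+(y^3)^2+(y^4\mp h)^2.
\]
As in Lemma~\ref{lem energy}, the upper sign corresponds to~\eqref{N}
and the lower one to~\eqref{D}. We have
\begin{equation}\label{Hess}
D^2q=2g+O(r^2+h^2).
\end{equation}
On $\partial M$, where $\nu=-\partial_4$ and $y^4=O(\epsilon r^2)$, we
compute $\partial_\nu q=\pm2h+O(\epsilon r^2+\epsilon rh)$. Since
$R^2\le h$ by~\eqref{R},
\begin{equation}\label{star}
\pm\partial_\nu q\ge h\quad\text{on }\partial M\cap\{r\le2R\}.
\end{equation}

Fix a smooth non-increasing function $\varphi$ that equals~1 on
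$(-\infty,1]$ and~0 on $[2,\infty)$. On $I_L$, consider
\[
\chi=q\,\varphi(r/R),\qquad V_L(t)=\int\chi|F|^2.
\]
We apply~\eqref{energy2}. Because $S$ is trace-free, \eqref{Hess}
gives $|\langle S,D^2\chi\rangle|\le C(r^2+h^2)|F|^2$ for $r\le R$. On
$A_R$, we have $|D^2\chi|\le C$. By~\eqref{sign}, \eqref{star}, and
$\partial_\nu r=0$,
\[
-S(\nu,\grad\chi)\ge\tfrac12h\,\varphi(r/R)|F|^2-C\gamma(r+h)|F|
\]
on $\partial M\cap\{r\le2R\}$. Where $r\le2\lambda$, the right-hand
side is at least $-C\lambda^2/h$ by Young's inequality. Where
$r\ge2\lambda$, we drop its first term and use~\eqref{trace}.
Altogether,
\begin{equation}\label{V'}
\begin{split}
-\frac{\dd V_L}{\dd t}\le{}&C\int_{r\le2R}(r^2+\lambda^2)\bigl(|J|^2+|F|^2\bigr)
+Ce_R^2\\
&+C\frac{\lambda^5}h+C\gamma\sum_{2\lambda\le\sigma\le R}\sigma^2[F]_\sigma.
\end{split}
\end{equation}

\emph{Step 4. The second moment is almost preserved.} We
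integrate~\eqref{V'} over $I_L$. By~\eqref{L J}, the term with $J$
contributes at most
\[
C\delta_L^2(\ell\lambda^2+R^4L^{-2})\le C\lambda^2\ell\delta_L^2/\theta.
\]
By~\eqref{L mom} and~\eqref{global}, the term with $|F|^2$ contributes
at most $C_\En\lambda^2L^2\le C_\En\lambda^2s_L$. The same bound holds
for the term $\lambda^5/h$. By~\eqref{L F} and the choice of $R$,
\[
\int_{I_L}e_R^2\,\dd t\le C\lambda^2(s_L+\delta_L^2/s_L)
\le C\lambda^2(s_L+\ell\delta_L^2/\theta).
\]
Finally, \eqref{L F} and the Cauchy-Schwarz inequality give
\[
\gamma\sum_{2\lambda\le\sigma\le R}\sigma^2\int_{I_L}[F]_\sigma\,\dd t
\le C(\gamma\ell L^2\lambda^2+R^4)\le C\lambda^2s_L.
\]
When we pass from $L$ to $2L$, the weight $\chi$ does not decrease.
Summing over $L$ with the help of~\eqref{summable}, we conclude that
\begin{equation}\label{preserved}
V_{L_1}(\tau)\ge V_{L_0}(L_0^2)-C_\En\theta\lambda^2,
\end{equation}
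where $L_1$ is the largest value of $L$.

For $r\ge\lambda/2$, we have $|y|\ge\lambda/4$ and $h\le\lambda/8$, so
$q\ge\lambda^2/64$. Hence $V_{L_0}(L_0^2)\ge\epsilon^2\lambda^2/512$
by~\eqref{initial} and~\eqref{R}. On the other hand,
$q\le C(r^2+h^2)$. Split the integral defining $V_{L_1}(\tau)$ at
$r=\theta\lambda$ and $r=\lambda$. Using~\eqref{global},
\eqref{start end}, and~\eqref{L mom}, we find
\[
V_{L_1}(\tau)\le(C_1\epsilon_1+C_\En\theta)\lambda^2
\]
with an absolute constant $C_1$. Fix
$\epsilon_1\in(0,\epsilon^2/16)$ so that
$C_1\epsilon_1\le\epsilon^2/1024$. For small $\theta$, these bounds
contradict~\eqref{preserved}.
\end{proof}

To verify~\eqref{start end}, we need to know that little energy
crosses a neck inward, even over a long time.

\begin{lemma}\label{lem flux}
There is a power of two $K=K(\En)\ge2$ such that, if
$\lambda\le K^{-5}$, $\tau\le\lambda^{-1/5}$, and~\eqref{neck} holds
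on $[0,\tau]$, then
\[
\int_{r\le\lambda}|F(\tau)|^2\le\int_{r\le K\lambda}|F(0)|^2+\epsilon_1.
\]
\end{lemma}

\begin{proof}
Write $K=\Lambda^2$, where $\Lambda\ge4$ is a power of two. With
$\varphi$ as above, put
\[
t_*=\Lambda^4\lambda^2,\qquad\varrho(t)=\lambda^{1/2}(t+t_*)^{1/4},\qquad
\xi=\varphi\Bigl(1+\frac{\log(r/\varrho(t))}{\log\Lambda}\Bigr).
\]
We have $\varrho\ge\varrho(0)=\Lambda\lambda$ and
$\Lambda\varrho\le2\lambda^{7/20}\le1$. The derivatives of $\xi$ are
supported in $\{\varrho\le r\le\Lambda\varrho\}$, where
$r^2\le t+t_*$. Therefore,
$|\dd\xi|^2+|\partial_t\xi|\le C/(r^2\log\Lambda)$.
Formula~\eqref{energy1}, Young's inequality, and~\eqref{static sum}
give
\[
\frac{\dd}{\dd t}\int\xi^2|F|^2
\le2\int\bigl(|\dd\xi|^2+|\partial_t\xi|\bigr)|F|^2
\le\frac C{\log\Lambda}\Bigl(\|J\|^2+\frac{\lambda^3}{\varrho^5}+\Lambda\varrho\Bigr).
\]
The integrals over $[0,\tau]$ of the three terms in parentheses are at
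most $\En$, $4/\Lambda$, and $2$. At time~0, the function $\xi$ is
supported in $\{r\le K\lambda\}$, and at time $\tau$ it equals~1 on
$\{r\le\lambda\}$. It remains to take $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm time}]
Take $\epsilon_1$ from Proposition~\ref{prop cost}, then $K$ from
Lemma~\ref{lem flux}, and then $\theta=\theta(\En,K)$. Put
$\lambda_j=(\theta/K)^j$ and $\ell_j=\log_2(2/\lambda_j)$. There is a
positive integer $j_0\le C_\En(1+\tau)$ such that
\[
\lambda_j\le K^{-5},\qquad\tau\le\lambda_j^{-1/5},\qquad
\ell_j\ge\theta^{-10}
\]
for all $j\ge j_0$. Let $j_1$ be the largest integer with
$\lambda_{j_1}\ge\mu$. Since $\log(1/\mu)\le C_\En(j_1+1)$, it
suffices to estimate $j_1$. We may assume $j_1>j_0$.

For $j_0\le j\le j_1$, let $t_j$ be the last time in $[0,\tau]$ at
which
\[
\int_{r\le\lambda_j}|F|^2\le m-\frac{\epsilon^2}2.
\]
The hypotheses ensure that $t_j$ exists and is less than $\tau$.
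Equality holds at $t_j$, and $t_j\le t_{j+1}$. On $[t_j,\tau]$, the
energy of $\{\lambda_j\le r\le2\}$ is at most
$\epsilon^2/2+\epsilon_1$. Thus~\eqref{neck} holds there with
$\lambda=\lambda_j$, and Lemma~\ref{lem flux} yields
$\int_{r\le K\lambda_j}|F(t_j)|^2\ge m-\epsilon_1$. It follows that
\[
\int_{\lambda_j\le r\le K\lambda_j}|F(t_j)|^2\ge\frac{\epsilon^2}4,\qquad
\int_{K\lambda_j\le r\le2}|F(t_j)|^2\le2\epsilon_1.
\]
As $K\lambda_{j+1}=\theta\lambda_j$, Proposition~\ref{prop cost}
applies on $[t_j,t_{j+1}]$ for $j_0\le j<j_1$. Hence either
$t_{j+1}-t_j\ge\theta^2/2$ or
\[
\gamma(t_{j+1}-t_j)+\int_{t_j}^{t_{j+1}}\|J\|^2\,\dd t
\ge\frac{\theta^2}{2\ell_j}\ge\frac1{C_\En j}.
\]
The first alternative occurs for at most $2\tau/\theta^2$ indices. We
sum the second over the remaining ones. Since $1/j$ is decreasing, we
obtain
\[
\log\frac{j_1}{j_0+2\tau/\theta^2}\le C_\En(\gamma\tau+\En),
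\]
which is the required estimate.
\end{proof}

\begin{remark}
We have $\gamma=0$ in interior charts, in case~\eqref{N}, and in
case~\eqref{D} with flat boundary values. Theorem~\ref{thm time} then
reads $\mu\ge\e^{-C_\En(1+\tau)}$. This agrees with the exponential
concentration of the equivariant solutions in~\cite{SST98}; see the
discussion in~\cite[Section~1]{Wa19}.
\end{remark}

\section{The curvature bound and long-time existence}\label{sec proofs}

We now combine the local estimates. Let $B(x,\rho)$ denote the metric
ball in $M$. Radii need no longer be dyadic.

\begin{proof}[Proof of Theorem~\ref{thm bound}]
Take $\En=\YM(0)$ and fix $\tau\in(0,T)$. In this proof, $C'$ denotes
constants depending only on $M$ and $\nabla(0)$. Define
\[
\mathcal C(\rho)=\sup_{t\in[0,\tau]}\,\sup_{x\in M}\int_{B(x,\rho)}|F(t)|^2.
\]
Call $x$ an $L$-center if $x\in\partial M$ or
$\dist(x,\partial M)\ge8L$. For small $L$, rescaling the boundary
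normal coordinates or the normal coordinates at an $L$-center by $L$
produces a standard chart. In this chart,
\[
B(x,sL/2)\subset\{r\le s\}\subset B(x,2sL),\qquad 0<s\le2.
\]
Choose $\rho_0\in(0,1)$, depending only on $M$ and $\nabla(0)$, so
that this holds for all $L\le100\rho_0$ and every ball of radius
$\rho_0$ has energy at most $\epsilon^2/2$ at time~0.

\emph{Step 1. Induction on the concentrated energy.} Suppose
$m\ge\epsilon^2$, $\rho\le\rho_0$, and
$\mathcal C(\rho)\le m+\epsilon_1$. Put
\[
\Psi(L)=\frac L{\exp_2\bigl(C_\En(1+\tau L^{-2})\bigr)},
\]
with $C_\En$ large. If $L\le\rho/4$ and $x$ is an $L$-center, then
Theorem~\ref{thm time}, applied after rescaling by $L$, shows that
$B(x,\Psi(L))$ has energy less than $m$ at every time in $[0,\tau]$.

Set $L_1=\rho/4$, $L_2=\Psi(L_1)/16$, and $\rho'=\Psi(L_2)$. If $x$ is
not an $L_2$-center, then $B(x,\rho')\subset B(x',\Psi(L_1))$ for some
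$x'\in\partial M$. Consequently, $\mathcal C(\rho')\le m$. There is a
$z_0=z_0(\En)$ such that the inequalities $z\ge\max\{z_0,\tau\}$ and
$1/L\le4z$ imply $16/\Psi(L)\le\exp_3z$. For such $z$, we conclude
that $1/\rho\le z$ implies $1/\rho'\le\exp_6z$.

Let $n=\lceil\En/\epsilon_1\rceil$. Then
$\mathcal C(\rho_0)\le\epsilon^2+n\epsilon_1$. After $n$ steps, we
obtain a radius $\rho\le\rho_0$ with
\begin{equation}\label{no conc}
\mathcal C(\rho)\le\epsilon^2,\qquad
1/\rho\le\exp_{6n}(z_0+\rho_0^{-1}+\tau).
\end{equation}

\emph{Step 2. A bound on the connection.} Put $w=|J|^4$.
Formulas~\eqref{evol J} and~\eqref{bdry 1form}, together with
$|\dd w|^2\le16|J|^6|\nabla J|^2$, give
\[
\frac{\dd}{\dd t}\|w\|^2+\frac12\|\dd w\|^2
\le C\int|F|w^2+C'\|w\|^2+C'\int_{\partial M}w^2.
\]
Choose functions $\chi_i$, supported in balls of radius $\rho$, with
$\sum\chi_i^2=1$ and $\sum|\dd\chi_i|^2\le C'\rho^{-2}$. Each of these
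balls lies in a standard chart after rescaling, so the Sobolev
inequality $\|\chi_iw\|_4\le C\|\dd(\chi_iw)\|$ holds with an absolute
constant. By~\eqref{no conc},
\[
\int|F|w^2\le\epsilon\sum_i\|\chi_iw\|_4^2
\le C\epsilon\|\dd w\|^2+C'\rho^{-2}\|w\|^2.
\]
The boundary integral is at most $C'\|w\|(\|w\|+\|\dd w\|)$. For small
$\epsilon$, we arrive at
$\frac{\dd}{\dd t}\|w\|^2\le C'\rho^{-2}\|w\|^2$. In view
of~\eqref{YM}, it follows that
\begin{equation}\label{L8}
P(t):=1+\|J(t)\|_8+\|\nabla(t)-\nabla(0)\|_8\le C'\e^{C'\tau/\rho^2},
\qquad t\le\tau.
\end{equation}

\emph{Step 3. A bound on the curvature.} The 2-form
$\omega=F(t)-F(0)$ has vanishing normal component in case~\eqref{N}
and vanishing tangential component in case~\eqref{D}. For such forms,
the $L^p$ Gaffney inequality~\cite{ISS99} states that
\[
\|\omega\|_{W^{1,8}}\le C'\bigl(\|\dd_{\nabla(0)}\omega\|_8
+\|\dd_{\nabla(0)}^*\omega\|_8+\|\omega\|_8\bigr).
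\]
(The bundle-valued version follows from the scalar one by a partition
of unity, since $\nabla(0)$ is a fixed smooth connection.) As
$\dn F=0$ and $\dn^*F=J$, the right-hand side is at most
$C'P(t)(1+\|\omega\|_\infty)$. The Gagliardo-Nirenberg inequality
\[
\|\omega\|_\infty\le C'\|\omega\|_{W^{1,8}}^{4/5}\|\omega\|^{1/5}
\]
and~\eqref{global} now give $\|F(t)\|_\infty\le C'P(t)^4$. Combining
this with~\eqref{no conc} and~\eqref{L8}, we obtain
$\|F(\tau)\|_\infty\le\exp_{6n+2}(C_0+\tau)$ for a suitable $C_0$.
\end{proof}

The deduction of Theorem~\ref{thm exist} uses the Donaldson-DeTurck
method; see~\cite[Section~6.3]{DK90} and, for three-manifolds with
boundary,~\cite{CG13}.

\begin{proof}[Proof of Theorem~\ref{thm exist}]
\emph{Step 1. Uniqueness.} Let $\nabla_1$ and $\nabla_2$ be solutions
with curvatures $F_1$ and $F_2$. In case~\eqref{D}, assume they induce
the same connection on $\partial M$. Put $\alpha=\nabla_2-\nabla_1$.
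Then
\[
\dd_{\nabla_1}\alpha=F_2-F_1-\alpha\wedge\alpha,\qquad
\dd_{\nabla_2}\alpha=F_2-F_1+\alpha\wedge\alpha.
\]
Since $\langle\alpha,\iota_\nu F_i\rangle=0$ on $\partial M$,
formula~\eqref{Green} gives
\begin{equation}\label{stable}
\begin{split}
\frac12\frac{\dd}{\dd t}\|\alpha\|^2
&=-\|F_2-F_1\|^2-\int\langle F_1+F_2,\alpha\wedge\alpha\rangle\\
&\le C\bigl(\|F_1\|_\infty+\|F_2\|_\infty\bigr)\|\alpha\|^2.
\end{split}
\end{equation}
In particular, solutions that agree at one time agree at all later
times.

\emph{Step 2. Short-time existence.} Fix a smooth connection
$\nabla_*$. In case~\eqref{D}, it should have the prescribed boundary
values. In case~\eqref{N}, its curvature should have no normal
component; any connection that is pulled back from $\partial M$ on a
geodesic collar will do. For $\widetilde\nabla=\nabla_*+\alpha$, with
curvature $\widetilde F$, consider the equation
\begin{equation}\label{DeTurck}
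\partial_t\alpha=-\dd_{\widetilde\nabla}^*\widetilde F
-\dd_{\widetilde\nabla}\dd_{\nabla_*}^*\alpha.
\end{equation}
We impose on $\alpha$ the absolute boundary condition with respect to
$\nabla_*$ in case~\eqref{N}, and the relative one in case~\eqref{D}.
The former implies $\widetilde F_{\nor}=0$.

Equation~\eqref{DeTurck} has the form
$(\partial_t+\Delta_*)\alpha=\mathcal N(\alpha)$, where $\Delta_*$ is
the Hodge Laplacian of $\nabla_*$. Here, $\mathcal N(\alpha)$ is the
sum of a term bilinear in $\alpha$ and $\nabla_*\alpha$ and a cubic
polynomial in $\alpha$, with smooth coefficients. Both boundary
conditions define parabolic problems for
$\partial_t+\Delta_*$~\cite{Gi95}. The Gaussian bounds for their
Green's kernels~\cite{EI70,Gr71} imply
\[
\|\nabla_*^j\e^{-t\Delta_*}\|_{L^8\to L^p}\le C_*t^{-j/2-2(1/8-1/p)}
\]
for $j\in\{0,1\}$, $p\in[8,\infty]$, and $t\in(0,1]$, with $C_*$
depending on $M$ and $\nabla_*$. Consider the norm
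\[
\sup_{0<t\le\tau_0}\bigl(\|\alpha\|_8+t^{1/4}\|\alpha\|_\infty
+t^{3/4}\|\nabla_*\alpha\|_\infty\bigr).
\]
On a ball in this norm, $t^{3/4}\mathcal N(\alpha)$ is bounded and
Lipschitz with values in $L^8$. The Duhamel integral therefore gains a
factor $\tau_0^{1/4}$. The contraction principle yields a solution
of~\eqref{DeTurck} on $[0,\tau_0]$, continuous in $L^8$, where
$\tau_0$ depends only on $M$, $\nabla_*$, and an upper bound for
$\|\alpha(0)\|_8$. By parabolic regularity, it is smooth for $t>0$.
Moreover, $t^{3/4}\|\widetilde F\|_\infty$ is bounded.

For $s\in(0,\tau_0)$, solve the ordinary differential equation
\[
(\partial_tU_s)U_s^{-1}=\dd^*_{\nabla_*}\alpha,\qquad U_s(s)=\mathrm{Id}.
\]
Then $\nabla^s(t)=U_s(t)^*\widetilde\nabla(t)$ is a solution
of~\eqref{YM} on $(0,\tau_0]$ with the chosen boundary condition, and
$\nabla^s(s)=\widetilde\nabla(s)$. In case~\eqref{D}, $U_s$ is the
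identity over $\partial M$. Thus the second statement of the theorem
will follow from the first.

\emph{Step 3. Continuation.} Let $\nabla(t)$ be a solution on $[0,T)$
with $T<\infty$, and take $\nabla_*=\nabla(0)$. By~\eqref{no conc}
and~\eqref{L8}, $\|\nabla(t)-\nabla_*\|_8$ is bounded on $[0,T)$. We
can therefore start the construction of Step~2 from $\nabla(t_0)$ at a
time $t_0<T$ such that $t_0+\tau_0>T$.

Fix $t_1\in(t_0,T)$. The function $\|\widetilde F\|_\infty$ is
integrable, and $\|\widetilde\nabla(s)-\nabla(s)\|\to0$ as
$s\downarrow t_0$. By~\eqref{stable}, $\nabla^s(t_1)\to\nabla(t_1)$ in
$L^2$. Equivalently,
\[
\widetilde\nabla(t_1)\circ U_s(t_1)-U_s(t_1)\circ\nabla(t_1)\to0
\quad\text{in }L^2.
\]
This expression is the covariant derivative of $U_s(t_1)$ with respect
to a fixed smooth connection in $\End E$. Since $G$ is compact, a
sequence of the $U_s(t_1)$ converges weakly in $W^{1,2}$ and almost
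everywhere to a gauge transformation $U$. The limit is parallel for
that connection and hence smooth. In case~\eqref{D}, it is the
identity over $\partial M$. The solution $U^*\nabla^{t_1}(t)$ agrees
with $\nabla(t)$ at $t_1$, and so on $[t_1,T)$. It extends $\nabla(t)$
beyond $T$. The maximal interval of existence is therefore
$[0,\infty)$.
\end{proof}

\begin{remark}
A solution over a manifold of dimension~2 or~3 pulls back to a
solution over the product of that manifold with a flat torus.
Theorem~\ref{thm bound} thus also excludes curvature blow-up in these
dimensions, for any boundary and any Dirichlet data.
\end{remark}

\begin{remark}
The number $N$ in Theorem~\ref{thm bound} comes from counting energy
levels, and we do not claim that it is optimal. In particular, we do
not prove that the curvature can grow faster than a single
exponential. Nor do we address the convergence of $\nabla(t)$ as
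$t\to\infty$.
\end{remark}

\end{document}
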